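\documentclass[10pt]{amsart}
\usepackage{amssymb, mathtools, enumitem}
\usepackage[hyperfootnotes=false]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\PP}{\mathsf{P}}
\newcommand{\CK}{\mathsf{C}_K}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Lip}{Lip}

\title[Gaps between lengths of geodesics]{Bounding gaps between lengths of geodesics via the many-object cobar construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for any two points of a closed Riemannian $n$-manifold of diameter $d$ and any $T\ge0$, the interval $(T,T+2nd]$ contains the length of a geodesic joining them. In particular, the two points are joined by $k$ geodesics of length less than $2nkd$. This answers the question, raised by Nabutovsky and Rotman, of whether their curvature-free bound $4nk^2d$ can be made linear in $k$. The diameter may be replaced by the largest distance from one of the endpoints, and for this version we show that the constant $2n$ is optimal in every dimension. It follows that there is no bound independent of the dimension, even for the second shortest geodesic. The upper bound comes from a many-object form of Adams' map with control on lengths: a long gap would make the homology carried by short paths a finite-dimensional module over the homology of the loop space.
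\end{abstract}

\maketitle

\section{Introduction}\label{section: introduction}

Let $M$ be a closed Riemannian manifold\footnote{Manifolds are connected and of positive dimension, and metrics are $C^\infty$. Homology has coefficients in a field $\Bbbk$.} of dimension $n$ and diameter $d$. For $p,q\in M$ and $k\ge1$, write
\[
\ell_k(p,q)
\]
for the infimum of the numbers $t$ such that there are $k$ distinct geodesics $[0,1]\to M$ from $p$ to $q$ of length at most $t$. Geodesics are distinguished as maps, so two of them may have the same image, and the constant one is counted when $p=q$. A theorem of Serre \cite{Serre} says that every $\ell_k(p,q)$ is finite. For generic points of a round sphere, $(k-1)d<\ell_k(p,q)<kd$. Our aim is to estimate $\ell_k(p,q)$ for an arbitrary metric in terms of $n$, $k$ and $d$ alone. Earlier estimates are of three kinds.

\begin{enumerate}[leftmargin=*, label=(\arabic*), ref=(\arabic*)]
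\item \label{item: metric} \textit{Linear bounds that depend on the metric.} Schwarz \cite{Schwarz} proved that $\ell_k(p,q)\le Ck$, where $C$ depends on the metric. Beach, Contreras Peruyero, Rotman and Searle \cite{BCRS} estimated $C$ for simply connected manifolds, in terms of bounds on curvature, volume, diameter and the lengths needed to contract short loops.

\item \label{item: quadratic} \textit{Curvature-free bounds in all dimensions.} Rotman \cite{Rotman} proved that $\ell_2(p,p)\le 2nd$, and Nabutovsky and Rotman \cite{NR09} extended this to $\ell_2(p,q)$. For arbitrary $k$ they obtained \cite{NR13a}
\begin{equation}\label{equation: quadratic}
\ell_k(p,q)\le 4nk^2d.
\end{equation}

\item \label{item: surfaces} \textit{Curvature-free linear bounds on surfaces.} On the $2$-sphere, Nabutovsky and Rotman \cite{NR11, NR13b} proved that $\ell_k(p,q)\le 22kd$. Cheng \cite{Cheng} lowered this to $8kd$, and to $6kd$ for $p=q$.
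\end{enumerate}

The problem, which goes back to Nabutovsky and Rotman (see \cite{NR07, NR11, NR13a}), is whether $\ell_k(p,q)\le c(n)kd$ in every dimension. To our knowledge, \eqref{equation: quadratic} has remained the best general estimate for $n\ge3$. Our first main result solves the problem in a stronger form, by bounding every gap in the set of lengths. Put
\[
r(q)=\max_{y\in M}\dist(q,y),\qquad\text{so that}\qquad d/2\le r(q)\le d.
\]

\begin{theorem}\label{theorem: gap}
Let $M$ be a closed Riemannian $n$-manifold and let $p,q\in M$. For every $T\ge0$ there is a geodesic from $p$ to $q$ whose length lies in $(T,\,T+2n\,r(q)]$.
\end{theorem}

Thus $\exp_p$ maps every spherical shell of width $2nd$ centered at the origin onto $M$. Starting from a minimizing geodesic and applying the theorem repeatedly gives:

\begin{corollary}\label{corollary: linear}
For all $p,q\in M$ and $k\ge1$,
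\[
\ell_k(p,q)\le \dist(p,q)+2n(k-1)d,
\]
and the $k$ geodesics may be chosen with pairwise different lengths. Every point of $M$ is the base point of $k$ nonconstant geodesic loops of length at most $2nkd$.
\end{corollary}

\begin{remark}
For $p=q$ and $T=0$, Theorem~\ref{theorem: gap} recovers Rotman's bound in \ref{item: quadratic} with the same constant. For $n=2$, Corollary~\ref{corollary: linear} gives $(4k-3)d$, which improves the bounds in \ref{item: surfaces}. For $k=2$ and $p\neq q$, the estimate of \cite{NR09} is smaller than ours by $\dist(p,q)$.
\end{remark}

The bounds in \ref{item: metric} come from representing homology classes of the loop space by short loops. The diameter does not control the lengths of such representatives \cite{FK, Liokumovich}. We show instead that a single long gap would allow one to shorten all classes at once.

Write $\PP M(p,q)$ for the space of Moore paths from $p$ to $q$, and $\PP^tM(p,q)$ for the subspace of $1$-Lipschitz paths of duration at most $t$. Concatenation makes $H_\bullet(\PP M(p,q))$ a right module over the homology of $\Omega_qM=\PP M(q,q)$. Our second main result is the following.

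\begin{theorem}\label{theorem: module}
Let $M$ be a complete Riemannian manifold, $p,q\in M$, $T\ge0$ and $j\ge2$. Let $f\colon(K,b)\to(M,q)$ be a map from a finite connected simplicial complex of dimension at most $j$, and let $\lambda>2\max_{x\in K}\dist(q,f(x))$. Suppose that the inclusions
\[
\PP^TM(p,q)\hookrightarrow \PP^{T+m\lambda}M(p,q),\qquad 1\le m\le j,
\]
induce isomorphisms in homology. Then the image of
\[
H_\bullet(\PP^TM(p,q))\to H_\bullet(\PP M(p,q))
\]
is stable under the action of $H_\bullet(\Omega_bK)$ through $f$.
\end{theorem}

\begin{corollary}\label{corollary: complex}
Let $M$, $j$ and $f$ be as above. Suppose that $f(K)$ lies within distance $r$ of $q$ and that $H_\bullet(\Omega_bK)\to H_\bullet(\Omega_qM)$ has infinite rank. Then, for all $p\in M$ and $T\ge\dist(p,q)$, there is a geodesic from $p$ to $q$ with length in $(T,T+2jr]$.

In particular, if $M$ is closed and $\pi_j(M)\otimes\mathbb{Q}\ne0$ for some odd $j\ge3$, then $n$ may be replaced by $j$ in Theorem~\ref{theorem: gap} and Corollary~\ref{corollary: linear}.
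\end{corollary}

\begin{remark}\label{remark: credit}
The proof of Theorem~\ref{theorem: module} is built on the treatment of Adams' cobar construction \cite{Adams} by Rivera and Wang \cite{RW}. They regard Adams' map as a dg functor into chains on the Moore path category, obtained by acyclic models. By lifting to the universal cover, they reprove the theorem of Rivera and Zeinalian \cite{RZ} that it is a quasi-equivalence for any fundamental group.

Having many objects matters here even when $M$ is simply connected. It lets us work with a fine triangulation without contracting its $1$-skeleton, an operation whose cost is not bounded by the diameter. The device of joining the vertices to a base point, at a cost of $2d$ per dimension, is taken from \cite{Rotman, NR13a}. Intervals free of local minima of the length are exploited in \cite{NR13a}. Our additional observation is that, across an interval free of all critical values, the cost has to be paid only on the generators of the cobar construction.
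\end{remark}

It remains to ask whether the factor $n$ is needed. The Zoll spheres of Balacheff, Croke and Katz \cite{BCK} show that $\ell_2(p,p)$ can slightly exceed $2d$, but we know of no earlier examples in which the ratio is large. Our third main result shows that Theorem~\ref{theorem: gap} is sharp.

\begin{theorem}\label{theorem: sharp}
For every $n\ge2$ and $c<2n$ there are a Riemannian metric on $S^n$ and a point $p$ such that every nonconstant geodesic loop at $p$ is longer than $c\,r(p)$.
\end{theorem}

\begin{corollary}\label{corollary: dimension}
For $n\ge2$, the supremum of $\ell_2(p,q)/d$ over all metrics on $S^n$ and all pairs $p\ne q$ is at least $n$. The same holds for $p=q$. Hence, for $k\ge2$, there is no estimate $\ell_k(p,q)\le c(k)\,d$ valid in all dimensions.
\end{corollary}

The examples are Jacobi metrics of a mechanical system with an inverse-square potential; see Section~\ref{section: sharp}. If Theorem~\ref{theorem: gap} is stated with $d$ in place of $r(q)$, the best constant lies between $n$ and $2n$. We do not determine it.

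\section{Main Constructions}\label{section: constructions}

This section introduces the filtration of the path category, a cobar category $\CK$ with a weight on its generators, and a functor $\Theta$ that turns weight into length.

\subsection{The path category filtered by length}

A Moore path in a space $Y$ is a map $\gamma\colon[0,S]\to Y$, and $S\ge0$ is its \emph{duration}. We write $C_\bullet$ for normalized cubical singular chains. Concatenation and the cross product make the complexes $C_\bullet(\PP Y(y,y'))$ into a dg category $\mathsf{C}^\square(\PP Y)$. Composition is written from left to right, so that $\partial(xy)=(\partial x)y+(-1)^{|x|}x\,\partial y$.

If $Y$ is a metric space, $\PP^tY(y,y')$ is the space of $1$-Lipschitz Moore paths of duration at most $t$. Concatenation maps $\PP^s\times\PP^t$ to $\PP^{s+t}$. Let $\Lip_t(y,y')$ be the space of $t$-Lipschitz paths $[0,1]\to Y$ from $y$ to $y'$, with the uniform topology. Rescaling time identifies $\PP^tY(y,y')$ with the space of pairs $(\gamma,S)$ such that $S\le t$ and $\gamma\in\Lip_S(y,y')$. By increasing $S$ to $t$, we see that the projection
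\begin{equation}\label{equation: Lip}
\PP^tY(y,y')\to\Lip_t(y,y')
\end{equation}
is a homotopy equivalence. These projections commute with the inclusions as $t$ grows.

We use classical Morse theory in the following form.

\begin{lemma}\label{lemma: Morse}
Let $M$ be complete and $0<T\le T'$. Suppose that no geodesic from $p$ to $q$ has length in $[T,T']$. Then $\PP^TM(p,q)\hookrightarrow\PP^{T'}M(p,q)$ is a homotopy equivalence, and the total homology of $\PP^TM(p,q)$ is finite-dimensional.
\end{lemma}

\begin{proof}
Choose $m$ such that $T'/\sqrt m$ is less than the injectivity radius at each point within distance $T'$ of $p$. For $t\le T'$, let $B_t$ be the set of tuples $(p=y_0,y_1,\dots,y_m=q)$ with
\[
E(y)\coloneqq m\sum_{i=1}^m\dist(y_{i-1},y_i)^2\le t^2.
\]
We view these as broken geodesics with breaks at the times $i/m$. The set $B_{T'}$ is compact, $E$ is smooth near it, and the critical points of $E$ there are the unbroken geodesics \cite[\S16]{Milnor}. Therefore $B_T$ is a compact manifold with boundary and a deformation retract of $B_{T'}$.

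By \eqref{equation: Lip}, it is enough to show that sampling at the times $i/m$ is a homotopy equivalence $\Lip_t(p,q)\to B_t$. An element of $B_t$ has length at most $t$, so reparametrization to constant speed gives a map in the other direction. Linear interpolation between the arclength function of a broken geodesic and that of its constant speed parametrization increases neither the energy nor the Lipschitz constant. Sampling does not increase energy, so the composite $B_t\to B_t$ is homotopic to the identity. For the other composite, first replace a path on each interval $[\frac{i-1}{m},\frac{i-1+s}{m}]$ by the minimizing geodesic, for $0\le s\le1$, and then apply the same interpolation. This homotopy stays in $\Lip_t(p,q)$.
\end{proof}

\subsection{The cobar category of a simplicial complex}

Let $K$ be a finite connected simplicial complex with totally ordered vertices. The dg category $\CK$ has the vertices as objects. As a graded $\Bbbk$-linear category it is free on the following generators, each of which has a \emph{weight} and a \emph{carrier}.

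\begin{enumerate}[leftmargin=*]
\item For each simplex $\sigma=(v_0<\dots<v_m)$ with $m\ge1$, there is a generator $[v_0\dots v_m]\colon v_0\to v_m$ of degree $m-1$, weight $m$ and carrier $\sigma$. Its differential is
\begin{equation}\label{equation: cobar}
D[v_0\dots v_m]=\sum_{i=1}^{m-1}(-1)^i\big([d_i\sigma]-[v_0\dots v_i][v_i\dots v_m]\big),
\end{equation}
where $d_i\sigma$ is the face omitting $v_i$.

\item For each edge $e=[vw]$, there are generators $e',e''\colon w\to v$ of degree $0$ and weight $1$, and generators $h'_e\colon v\to v$ and $h''_e\colon w\to w$ of degree $1$ and weight $2$. All four are carried by that edge, and
\[
Dh'_e=ee'-1_v,\qquad Dh''_e=e''e-1_w.
\]
\end{enumerate}

Formula \eqref{equation: cobar} is the usual many-object cobar differential, and $D^2=0$. The second family makes the edges invertible up to homotopy, in the spirit of the extended cobar construction of Hess and Tonks \cite{HT}.

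The weight of a word is the sum of the weights of its letters. For any generator $g$, the words occurring in $Dg$ have weight at most that of $g$. Their letters have smaller degree than $g$ and are carried by faces of the carrier of $g$. If $\dim K\le j$ and $j\ge2$, every generator has weight at most $j$.

\subsection{Adams' map with short paths}\label{subsection: Theta}

Realize $K$ linearly in a Euclidean space, and fix numbers $R>0$ and $\lambda$ such that every simplex has diameter at most $\lambda-2R$. Form $\widehat K$ by attaching a segment of length $R$ at each vertex $v$, and call its free end $\hat v$. For a simplex or subcomplex $L$, let $\widehat L$ be the union of $L$ and the segments at its vertices. We give each $\widehat\sigma$ its path metric.

\begin{lemma}\label{lemma: Theta}
There is a dg functor $\Theta\colon\CK\to\mathsf{C}^\square(\PP\widehat K)$, with $\Theta(v)=\hat v$, such that
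\[
\Theta(g)\in C_\bullet\big(\PP^{m\lambda}\widehat\sigma(\hat v,\hat w)\big)
\]
for every generator $g\colon v\to w$ of weight $m$ and carrier $\sigma$. It sends each generator of degree $0$ to a single path.
\end{lemma}

\begin{proof}
The space $\widehat\sigma$ is obtained by gluing convex Euclidean sets at points. It is therefore $\mathrm{CAT}(0)$, and its metric is convex \cite[II.11.1, II.2.2]{BH}. Hence the pointwise geodesic interpolation between two $t$-Lipschitz paths consists of $t$-Lipschitz paths. Since $\dist(\hat v,\hat w)\le\lambda$, it follows from \eqref{equation: Lip} that $\PP^t\widehat\sigma(\hat v,\hat w)$ is nonempty and contractible for all $t\ge\lambda$.

We define $\Theta(g)$ by induction on $|g|$. If $|g|=0$, take any point of $\PP^\lambda\widehat\sigma(\hat v,\hat w)$. Otherwise $\Theta(Dg)$ is already defined. Weights and durations both add under composition, so $\Theta(Dg)$ is a cycle on $\PP^{m\lambda}\widehat\sigma(\hat v,\hat w)$. If $|g|=1$, it is a difference of two points. In every case it bounds in this contractible space, and we let $\Theta(g)$ be a bounding chain.
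\end{proof}

The following form of the cobar theorem is proved in Section~\ref{section: cover}.

\begin{proposition}\label{proposition: cobar}
For any vertices $b$ and $v$, the map
\[
\Theta\colon\CK(b,v)\to C_\bullet(\PP\widehat K(\hat b,\hat v))
\]
is a quasi-isomorphism.
\end{proposition}

\section{The action on short paths (Theorem~\ref{theorem: module}) and the gap estimate (Theorem~\ref{theorem: gap})}\label{section: action}

We first transfer the action of $\CK$ from all paths to short paths. The transfer is a filtered version of a standard construction in homological perturbation theory; compare \cite{Gugenheim}. The statements about geodesics then follow from Lemma~\ref{lemma: Morse}.

\subsection{Proof of Theorem~\ref{theorem: module}}

Choose $R$ with $\max_x\dist(q,f(x))<R<\lambda/2$. After a subdivision and a small based homotopy, we may assume that $b$ is a vertex and that $f$ is smooth on each simplex, with image still within distance $R$ of $q$. Rescale a linear realization of $K$ so that $f$ is $1$-Lipschitz on each simplex. Then subdivide until all simplices have diameter at most $\lambda-2R$, and construct $\widehat K$ and $\Theta$ as in Section~\ref{subsection: Theta}.

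Extend $f$ to $\hat f\colon\widehat K\to M$ by mapping the segment at $v$, with constant speed, onto a minimizing geodesic from $f(v)$ to $q$. Then $\hat f$ is $1$-Lipschitz on each $\widehat\sigma$ and sends every $\hat v$ to $q$. Thus $\theta=\hat f_*\circ\Theta$ is a dg functor from $\CK$ to the dg algebra $C_\bullet(\Omega_qM)$. Set
\[
V_m=C_\bullet(\PP^{T+m\lambda}M(p,q))\subset V=C_\bullet(\PP M(p,q)),\qquad m\ge0.
\]
For a word $a$ of weight $w$ we have $V_m\,\theta(a)\subset V_{m+w}$. The theorem reduces to the following lemma.

\begin{lemma}\label{lemma: transfer}
There are bilinear operations assigning to $x\in V_0$ and a morphism $a$ of $\CK$ elements $x\cdot a\in V_0$ and $\HH(x,a)\in V$, of degrees $|x|+|a|$ and $|x|+|a|+1$, such that
\begin{align}
\partial(x\cdot a)&=\partial x\cdot a+(-1)^{|x|}x\cdot Da,\label{equation: action}\\
x\,\theta(a)-x\cdot a&=\partial\HH(x,a)+\HH(\partial x,a)+(-1)^{|x|}\HH(x,Da).\label{equation: homotopy}
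\end{align}
\end{lemma}

Indeed, let $x\in V_0$ and $a\in\CK(b,b)$ be cycles. By the lemma, $x\,\theta(a)$ is homologous in $V$ to the cycle $x\cdot a\in V_0$. By Proposition~\ref{proposition: cobar}, the classes $[\theta(a)]$ exhaust the image of $H_\bullet(\Omega_{\hat b}\widehat K)$ in $H_\bullet(\Omega_qM)$. This is also the image of $H_\bullet(\Omega_bK)$, because $\widehat K$ deformation retracts to $K$ and $\hat f$ is constant on the segment at $b$. Theorem~\ref{theorem: module} follows.

\begin{proof}[Proof of Lemma~\ref{lemma: transfer}]
We define the operations on generators and extend them to words by the rules $x\cdot1=x$, $\HH(x,1)=0$ and
\[
x\cdot(aa')=(x\cdot a)\cdot a',\qquad \HH(x,aa')=\HH(x,a)\,\theta(a')+\HH(x\cdot a,a').
\]
These rules are compatible with associativity. We require in addition that
\begin{equation}\label{equation: weight}
\HH(x,a)\in V_w\quad\text{for every word $a$ of weight $w$.}
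\end{equation}

Suppose that \eqref{equation: action}--\eqref{equation: weight} hold for $a$ and $a'$. Then \eqref{equation: action} and \eqref{equation: weight} clearly hold for $aa'$. On the right side of \eqref{equation: homotopy} for $aa'$, the two terms containing $\HH(x,a)\theta(Da')$ cancel. The remaining terms add up to
\[
\big(x\,\theta(a)-x\cdot a\big)\theta(a')+\big((x\cdot a)\,\theta(a')-(x\cdot a)\cdot a'\big)=x\,\theta(aa')-x\cdot(aa').
\]
So it suffices to treat the generators, which we do by induction on their degree.

Let $g$ be a generator, of weight $m\le j$. The operations are already defined on $Dg$. Put
\[
\beta(x)=x\,\theta(g)-(-1)^{|x|}\HH(x,Dg).
\]
By \eqref{equation: weight}, $\beta$ maps $V_0$ to $V_m$. By \eqref{equation: homotopy} for the cycle $Dg$,
\begin{align}\nonumber
\partial\beta(x)-\beta(\partial x)&=(-1)^{|x|}\big(x\,\theta(Dg)-\partial\HH(x,Dg)-\HH(\partial x,Dg)\big)\\
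&=(-1)^{|x|}\,x\cdot Dg\ \in V_0.\label{equation: beta}
\end{align}
By hypothesis, $V_0\subset V_m$ is a quasi-isomorphism of complexes over a field. Hence there are a chain retraction $\pi\colon V_m\to V_0$ and a map $\eta\colon V_m\to V_m$ of degree $1$ with $\partial\eta+\eta\partial=1-\pi$ and $\eta|_{V_0}=0$. Define
\[
x\cdot g=\pi\beta(x),\qquad \HH(x,g)=\eta\beta(x).
\]
Then \eqref{equation: weight} holds. Applying $\pi$ to \eqref{equation: beta} gives \eqref{equation: action}. Applying $\eta$ to \eqref{equation: beta} gives $\eta\beta(\partial x)=\eta\partial\beta(x)$, so
\[
\partial\HH(x,g)+\HH(\partial x,g)=(\partial\eta+\eta\partial)\beta(x)=\beta(x)-x\cdot g.
\]
This is \eqref{equation: homotopy}.
\end{proof}

\begin{remark}
A cycle representing a given class in $H_\bullet(\Omega_bK)$ may involve words of enormous weight, and the chains $\HH(x,a)$ may then contain very long paths. This does no harm, since $\pi$ and $\eta$ are needed only on $V_1,\dots,V_j$. It is the reason why the number of simplices does not enter the estimate.
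\end{remark}

\subsection{Proof of Corollary~\ref{corollary: complex}}

Suppose that no geodesic from $p$ to $q$ has length in $(T,T+2jr]$. The set of lengths is the image of the closed set $\exp_p^{-1}(q)$ under the norm, so it is closed. Hence there is $\delta>0$ such that, with $T_1=T+\delta$ and $\lambda=2r+\delta$, no length lies in $[T_1,T_1+j\lambda]$.

Let $J$ be the image of $H_\bullet(\PP^{T_1}M(p,q))$ in $H_\bullet(\PP M(p,q))$. By Lemma~\ref{lemma: Morse} and Theorem~\ref{theorem: module}, $J$ is finite-dimensional and stable under $H_\bullet(\Omega_bK)$. It contains the class of a minimizing geodesic $\gamma$. Concatenation with $\gamma$ is a homotopy equivalence $\Omega_qM\to\PP M(p,q)$, so $J$ contains a copy of the image of $H_\bullet(\Omega_bK)$ in $H_\bullet(\Omega_qM)$. That image is infinite-dimensional, which is a contradiction.

For the last assertion, let $f\colon S^j\to M$ have infinite order in $\pi_j(M)$, and take $\Bbbk=\mathbb{Q}$ and $r=r(q)$. By the Milnor--Moore theorem \cite[Appendix]{MM}, the rational homology of the identity component of $\Omega_qM$ is the enveloping algebra of its rational homotopy Lie algebra. The class of $f$ has even degree $j-1$ in this Lie algebra, so all its powers are nonzero. The first part now applies for $T\ge\dist(p,q)$. For smaller $T$, a minimizing geodesic has the required length. \qed

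\subsection{Proof of Theorem~\ref{theorem: gap}}

If $T<\dist(p,q)$, take a minimizing geodesic. If $n=1$, then $M$ is a circle of length $2r(q)$ and the statement is clear. Otherwise we apply Corollary~\ref{corollary: complex} to a triangulation $f\colon K\to M$, with $j=n$ and $r=r(q)$.

We need that $H_\bullet(\Omega_qM)$ is infinite-dimensional, and we recall Serre's argument. If $\pi_1(M)$ is infinite, then $H_0(\Omega_qM)$ is infinite-dimensional. If $\pi_1(M)$ is finite, the universal cover $\widetilde M$ is closed and simply connected. Suppose that $H_\bullet(\Omega\widetilde M)$ had a top nonzero degree $t$. Then $H_n(\widetilde M)\otimes H_t(\Omega\widetilde M)\ne0$ would survive in the spectral sequence of the path fibration, whose total space is contractible. \qed

\section{The functor $\Theta$ and the universal cover}\label{section: cover}

This section proves Proposition~\ref{proposition: cobar}; lengths play no role in it. The proposition is a variant of the theorem of \cite{RZ}. We give a proof because $\CK$ and $\Theta$ differ from the category and functor considered there. The strategy is that of \cite[Section~4]{RW}: decompose both sides according to the endpoints of lifts to the universal cover, and then argue as in the simply connected case.

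A \emph{right module} $N$ over $\CK$ consists of complexes $N(v)$ and associative, unital chain maps $N(v)\otimes\CK(v,w)\to N(w)$. Because of the generators $h_e'$ and $h_e''$, every edge $e$ acts on $N$ by a quasi-isomorphism. For a subcomplex $L\subset K$, we form a twisted tensor product in the sense of Brown \cite{Brown}:
\[
\Tw_L(N)=\bigoplus_{\sigma=(v_0<\dots<v_m)\in L}N(v_0)\otimes\sigma.
\]
Here $\sigma$ has degree $m\ge0$, and the differential is
\begin{multline}\label{equation: twisted}
\partial(x\otimes\sigma)=\partial x\otimes\sigma\\
+(-1)^{|x|}\sum_{i=1}^m(-1)^i\big(x\otimes d_i\sigma-x[v_0\dots v_i]\otimes(v_i,\dots,v_m)\big).
\end{multline}
This is \eqref{equation: cobar} for the simplex obtained from $\sigma$ by adding a new last vertex, so $\partial^2=0$. We compare the modules
\[
Q(v)=\CK(b,v),\qquad P(v)=C_\bullet(\PP\widehat K(\hat b,\hat v)),
\]
where $\CK$ acts on $P$ through $\Theta$.

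\begin{lemma}\label{lemma: Q}
The homology of $\Tw_K(Q)$ is one-dimensional, spanned by $1_b\otimes(b)$.
\end{lemma}

\begin{proof}
Let $Q_*=\bigoplus_vQ(v)$. Let $\epsilon\colon Q_*\to\Bbbk$ be the chain map sending words of degree $0$ to $1$ and all other words to $0$. For a generator $g$ with source $v$, put $\bar g=g-1_v$ if $|g|=0$, and $\bar g=g$ otherwise. By induction on the number of letters, the elements $x\bar g$, where $x$ is a word from $b$ to the source of $g$, form a basis of $I=\ker\epsilon$. Let $I'\subset I$ be spanned by those for which $g$ is a simplex.

The summands of $\Tw_K(Q)$ indexed by vertices form a copy of $Q_*$. For $\dim\sigma\ge1$, the component of $\partial(x\otimes\sigma)$ in $Q_*$ is $\pm x\overline{[\sigma]}$. So $\Tw_K(Q)$ is the cone of an injective chain map into $Q_*$ with image $I'$, and it is quasi-isomorphic to $Q_*/I'$.

It remains to see that $I/I'$ is acyclic. For an edge $e=[vw]$,
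\[
Dh_e'=e\,\overline{e'}+\bar e,\qquad Dh_e''=e''\,\bar e+\overline{e''}.
\]
Terms ending in $\bar e$ vanish modulo $I'$. Hence $I/I'$ is the direct sum, over the edges, of the cone of $e\colon Q(v)\to Q(w)$ and the cone of the identity of $Q(w)$. Both are acyclic.
\end{proof}

\begin{lemma}\label{lemma: P}
The homology of $\Tw_K(P)$ is one-dimensional, spanned by $1_{\hat b}\otimes(b)$.
\end{lemma}

\begin{proof}
For each simplex $\sigma=(v_0<\dots<v_m)$, the space of Moore paths in $\widehat\sigma$ starting at $\hat v_0$, with free endpoint, is contractible. By induction on $m$ we may choose $m$-chains $\kappa(\sigma)$ on these spaces such that $\kappa(v)=1_{\hat v}$ and
\[
\partial\kappa(\sigma)=\sum_{i=1}^m(-1)^i\big(\kappa(d_i\sigma)-\Theta[v_0\dots v_i]\,\kappa(v_i,\dots,v_m)\big).
\]
Indeed, the right side is a cycle by the calculation giving $\partial^2=0$ in \eqref{equation: twisted}, and for $m=1$ it is a difference of two points.

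Let $E_L$ be the space of Moore paths in $\widehat K$ from $\hat b$ to a point of $\widehat L$. We obtain chain maps
\[
\Psi_L\colon\Tw_L(P)\to C_\bullet(E_L),\qquad x\otimes\sigma\mapsto x\,\kappa(\sigma),
\]
natural in $L$. Since $E_K$ is contractible, it suffices to prove that every $\Psi_L$ is a quasi-isomorphism. We use induction on the number of simplices of $L$, the empty case being trivial.

Suppose first that $L$ is a closed simplex with last vertex $w$. The endpoint map $E_L\to\widehat L$ is a fibration over a contractible base, so $P(w)\to C_\bullet(E_L)$ is a quasi-isomorphism. Filter $\Tw_L(P)$ by the number of vertices of $\sigma$ other than $w$. The bottom stage is $P(w)\otimes(w)$. Each higher quotient is a sum of cones of identity maps, pairing a simplex $\sigma$ not containing $w$ with $\sigma\cup\{w\}$. Hence $P(w)\to\Tw_L(P)$ is a quasi-isomorphism, and so is $\Psi_L$.

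Otherwise $L$ is the union of two proper subcomplexes. Both sides have Mayer--Vietoris sequences for this decomposition. For $E_L$, this follows by pulling back regular neighborhoods along the endpoint fibration. The five lemma completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition: cobar}]
Let $N$ be the cone of the module map $\Theta\colon Q\to P$. By Lemmas~\ref{lemma: Q} and~\ref{lemma: P}, $\Tw_K(N)$ is acyclic. We must show that each $N(v)$ is acyclic.

The vertices $\tilde v$ of the universal cover $\widetilde K$ lying over $v$ are the homotopy classes of paths from $b$ to $v$. A path in $\widehat K$ from $\hat b$ to $\hat v$ determines such a class. So does a word in $\CK(b,v)$, by joining the source and target of each letter inside its carrier. Since carriers are simply connected, $D$ and $\Theta$ preserve these classes. Therefore
\[
N(v)=\bigoplus_{\tilde v\mapsto v}N(\tilde v),\qquad \Tw_K(N)=\bigoplus_{\tilde\sigma\in\widetilde K}N(\tilde v_0)\otimes\tilde\sigma.
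\]
The edges of $\widetilde K$ act by isomorphisms on the groups $H_t(N(\tilde v))$. By \eqref{equation: cobar} for $m=2$, these isomorphisms define a local system on $\widetilde K$, which is necessarily constant. Filtering \eqref{equation: twisted} by the dimension of $\sigma$ thus gives a first quadrant spectral sequence
\[
E^2_{s,t}=H_s(\widetilde K)\otimes H_t(N(\tilde b))\ \Longrightarrow\ 0.
\]
If $t$ were the least degree with $H_t(N(\tilde b))\ne0$, then $E^2_{0,t}$ would survive. Hence $N(\tilde b)$ is acyclic, and so is every $N(\tilde v)$.
\end{proof}

\section{Optimality of the constant}\label{section: sharp}

We now prove Theorem~\ref{theorem: sharp}, independently of the preceding sections. The sphere will be a potential well whose boundary is collapsed to the point $p$. The boundary has $n+1$ sides, and every point of the well is within distance about $\rho$ of one of them. The forces are arranged so that an orbit which starts and ends at rest must visit every side, and passing from one side to another costs about $2\rho$. The shape of the well is reminiscent of Bos' disc without orthogonal chords \cite{Bos}.

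\subsection{From potential wells to spheres}

Let $(\Sigma,g_0)$ be a Riemannian $n$-manifold. Let $W$ be a smooth function on $\Sigma$ with regular value $0$, such that $Z=\{W\ge0\}$ is diffeomorphic to a closed disc. By an \emph{orbit} we mean a solution of
\[
\nabla_{\dot x}\dot x=\tfrac12\nabla W,\qquad |\dot x|^2=W(x).
\]
By the Maupertuis--Jacobi principle, orbits in the interior of $Z$ are the reparametrized geodesics of the \emph{Jacobi metric} $Wg_0$, with length $\int W\,dt$. A \emph{brake orbit} is an orbit $x\colon[0,\tau]\to Z$, with $\tau>0$, that has both ends on $\partial Z$. The coordinates in the next proof go back to Seifert \cite{Seifert}.

\begin{lemma}\label{lemma: closing}
Suppose that every brake orbit has length greater than $L$, and that every point of $Z$ is joined to $\partial Z$ by a path of Jacobi length at most $r$. Then there are a metric on $S^n$ and a point $p$ with $r(p)\le r$ such that every nonconstant geodesic loop at $p$ has length greater than $L$.
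\end{lemma}

\begin{proof}
For $z\in\partial Z$, let $x_z$ be the orbit starting at rest at $z$, and put $s(z,t)=\int_0^tW(x_z)\,dt$. Since $x_z(t)$ is even in $t$, it is a smooth function of $(z,t^2)$. Its derivative with respect to $t^2$ at $t=0$ is $\frac14\nabla W(z)$, which is transverse to $\partial Z$. So, for small $s_0>0$, the pairs $(z,s)\in\partial Z\times(0,s_0]$ are coordinates on a collar of $\partial Z$ with the boundary removed.

We have $\langle\dot x,\partial_tx\rangle=\partial_ts$ and
\[
\partial_t\langle\dot x,\partial_zx\rangle=\tfrac12\partial_zW(x)+\tfrac12\partial_z|\dot x|^2=\partial_t\partial_zs,
\]
and both $\langle\dot x,\partial_zx\rangle$ and $\partial_zs$ vanish at $t=0$. Hence $ds=\langle\dot x,dx\rangle$. The orbits $x_z$ are therefore orthogonal to the level sets of $s$, and the Jacobi metric has the form $ds^2+g_s$ on the collar.

Identify $Z$ with the unit disc, and so $\partial Z$ with $S^{n-1}$. For $0<\delta<s_0$, alter the family $g_s$ smoothly in the range $s<\delta$, so that near $s=0$ it is $s^2$ times the round metric. Adding a point $p$ at $s=0$ gives a smooth metric on $S^n$. A path in $Z$ from $\{s=\delta\}$ to $\partial Z$ has Jacobi length at least $\delta$, and it can be replaced by the radial segment to $p$, which has length $\delta$. Hence $r(p)\le r$.

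Suppose that, for a sequence $\delta\to0$, the resulting metric has a nonconstant geodesic loop at $p$ of length at most $L$. The loop leaves $p$ radially, crosses the whole collar, and follows some $x_z$ until it first returns to $\{s=\delta\}$, say at time $\tau$. Thus
\[
s_0\le\int_0^\tau W(x_z)\,dt\le L.
\]
The energy level is compact and no orbit remains on $\partial Z$. So the integral of $W$ along any orbit over a unit time interval has a uniform positive lower bound, and the times $\tau$ are bounded. A subsequence of the pairs $(z,\tau)$ converges and yields a brake orbit with length in $[s_0,L]$. This is a contradiction, so every sufficiently small $\delta$ works.
\end{proof}

\subsection{The potential}

Let $\Sigma$ be the part of the unit sphere in $\RR^{n+1}$ on which the coordinates $x_0,\dots,x_n$ are positive, with the round metric. Put $u_i=\log x_i$. This identifies $\Sigma$ with the vector space $\RR^{n+1}/\RR(1,\dots,1)$. Fix $0<\varepsilon<1/(2n^2)$, and define functions on the positive orthant by
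\begin{gather*}
S_i=-\log\sum_{l\ne i}e^{u_i-u_l},\qquad G_i=\frac1n\sum_{l\ne i}(u_l-u_i),\\
F_i=(1-\varepsilon)S_i+\varepsilon G_i,\qquad \Phi=\log\sum_{i=0}^ne^{F_i}.
\end{gather*}
They are invariant under rescaling $x$. They satisfy $\sum_iG_i=0$ and
\begin{gather}
\min_{l\ne i}(u_l-u_i)-\log n\le S_i\le\min_{l\ne i}(u_l-u_i)\le G_i,\label{equation: softmin}\\
\frac{\partial F_i}{\partial u_i}=-1,\qquad \frac{\partial F_l}{\partial u_i}\ge\frac\varepsilon n\quad(l\ne i).\label{equation: signs}
\end{gather}
We write $w_i=e^{F_i-\Phi}$, so that $\sum w_i=1$ and $d\Phi=\sum w_i\,dF_i$. Choose $\rho>1+\log(n+1)$ so large that
\[
\rho'\coloneqq(1-2n^2\varepsilon)\rho-1-\log(2n/\varepsilon)
\]
is positive, and put $Z=\{x\in\Sigma:\Phi(x)\le\rho\}$.

\begin{lemma}\label{lemma: disc}
The set $Z$ is a smooth closed disc, and $d\Phi\neq0$ wherever $\Phi\ge\rho-1$.
\end{lemma}

\begin{proof}
If $u_i$ is the smallest coordinate, \eqref{equation: softmin} gives
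\begin{equation}\label{equation: proper}
\Phi\ge F_i\ge\frac\varepsilon n\big(\max_lu_l-\min_lu_l\big)-\log n.
\end{equation}
So $Z$ is compact. Let $Y=\sum u_l\,\partial/\partial u_l$. Then $YG_i=G_i$. Also $YS_i$ is a weighted average of the numbers $u_l-u_i$ with $l\ne i$, so $YS_i\ge S_i$. Hence
\[
Y\Phi\ge\sum w_iF_i=\Phi+\sum w_i\log w_i\ge\Phi-\log(n+1),
\]
which is positive for $\Phi\ge\rho-1$. At $u=0$ we have $\Phi\le\log(n+1)$. Thus every ray from the origin of $\RR^{n+1}/\RR(1,\dots,1)$ crosses $\partial Z$ exactly once, and transversally.
\end{proof}

For a large parameter $\nu$, define on the positive orthant
\[
U=\sum_{i=0}^nx_i^{-2},\qquad B=e^{\nu(\Phi-\rho)},\qquad W=U(1-B).
\]
On $\Sigma$ we have $\{W\ge0\}=Z$, and $0$ is a regular value of $W|_\Sigma$. From now on $\nabla$ denotes the gradient in $\RR^{n+1}$. Since $W$ is homogeneous of degree $-2$, the component of $\frac12\nabla W$ normal to $\Sigma$ is $-Wx$. Along an orbit in $\Sigma$ this equals the normal acceleration $-|\dot x|^2x$. So orbits satisfy
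\begin{equation}\label{equation: Newton}
\ddot x=\tfrac12\nabla W=\tfrac12(1-B)\nabla U-\tfrac\nu2\,UB\,\nabla\Phi\qquad\text{in }\RR^{n+1}.
\end{equation}

\begin{lemma}\label{lemma: radius}
Every point of $Z$ is joined to $\partial Z$ by a path of Jacobi length at most $\rho+n$.
\end{lemma}

\begin{proof}
Let $u_i$ be the smallest coordinate of the point. Decrease $u_i$ at unit rate while keeping the other coordinates fixed, and project the resulting path $x(t)$ radially to $\Sigma$. By \eqref{equation: signs} and \eqref{equation: proper}, the projected path meets $\partial Z$ by the time $\rho+\log n$.

We have $W\le U$, and by homogeneity radial projection does not increase lengths in the metric $U|dx|^2$. Moreover,
\[
\sqrt U\,|\dot x|\le\sqrt{1+ne^{-2t}}\le1+\tfrac n2e^{-2t}.
\]
The length is therefore at most $\rho+\log n+n/4\le\rho+n$.
\end{proof}

\begin{lemma}\label{lemma: brake}
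There is a constant $C$, depending only on $n$, $\varepsilon$ and $\rho$, such that for all large $\nu$ every brake orbit has length at least $(1-C/\nu)\,2n\rho'$.
\end{lemma}

\begin{proof}
Let $x\colon[0,\tau]\to Z$ be a brake orbit, so that $\dot x(0)=\dot x(\tau)=0$. Put
\[
\Lambda=\int_0^\tau\sum_{i=0}^n|\dot u_i|\,dt.
\]

\emph{Step 1. The orbit visits every side.} For each $i$, Rolle's theorem gives a time $t_i$ with $\ddot x_i(t_i)=0$. By \eqref{equation: Newton}, at that time
\begin{equation}\label{equation: balance}
2x_i^{-2}(1-B)=-\nu\,UB\,\frac{\partial\Phi}{\partial u_i}.
\end{equation}
Where $\Phi\le\rho-1$ we have $B\le e^{-\nu}$. Since $Z$ is compact and independent of $\nu$, equation \eqref{equation: balance} has no solution there once $\nu$ is large. So $\Phi>\rho-1$ at $t_i$.

The left side of \eqref{equation: balance} is nonnegative, so by \eqref{equation: signs}
\[
0\ge\frac{\partial\Phi}{\partial u_i}\ge-w_i+(1-w_i)\frac\varepsilon n.
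\]
It follows that $w_i\ge\varepsilon/(2n)$, and hence
\begin{equation}\label{equation: visit}
F_i(t_i)\ge\rho-1-\log(2n/\varepsilon)>0.
\end{equation}

\emph{Step 2. We have $\Lambda\ge2n\rho'$.} We may assume that $\Lambda\le2n\rho$. By \eqref{equation: softmin} and \eqref{equation: visit}, $G_i(t_i)>0$. Since $|\dot G_i|\le\sum_l|\dot u_l|$, each $G_i$ is at least $-\Lambda$ along the whole orbit. As $\sum G_i=0$, each $G_i$ is also at most $n\Lambda\le2n^2\rho$. Now \eqref{equation: visit} gives $(1-\varepsilon)S_i(t_i)\ge\rho'$, so by \eqref{equation: softmin}
\[
u_l(t_i)-u_i(t_i)\ge\rho'\qquad\text{for all }l\ne i.
\]
Therefore the $n+1$ times $t_i$ are distinct, and $u_l-u_i$ changes by at least $2\rho'$ between $t_i$ and $t_l$. Summing over the $n$ intervals between consecutive times proves the claim.

\emph{Step 3. The wall removes little length.} The estimate here is of the kind used by Benci and Giannoni \cite{BG} to approximate billiards by steep potentials. Since $\dot\Phi$ vanishes at both ends, $\int_0^\tau\ddot\Phi\,dt=0$. By \eqref{equation: Newton}, this reads
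\[
\frac\nu2\int_0^\tau UB|\nabla\Phi|^2\,dt=\int_0^\tau\Big(\operatorname{Hess}\Phi(\dot x,\dot x)+\tfrac12(1-B)\langle\nabla U,\nabla\Phi\rangle\Big)\,dt.
\]
The integrand on the right is bounded independently of $\nu$, because $|\dot x|^2\le U$ and $0\le B\le1$ on $Z$. By Lemma~\ref{lemma: disc}, $|\nabla\Phi|$ has a positive lower bound on $Z\cap\{\Phi\ge\rho-1\}$. On the rest of $Z$ we have $B\le e^{-\nu}\le1/\nu$. Since $U\ge1$ on $\Sigma$, there is a constant $C$ as in the statement with
\[
\int_0^\tau UB\,dt\le\frac{C\tau}{\nu}\le\frac C\nu\int_0^\tau U\,dt.
\]
Finally, $\sum|\dot u_i|\le\sqrt U\,|\dot x|\le U$ by the Cauchy--Schwarz inequality. For $\nu>C$, the length of the orbit is therefore
\[
\int_0^\tau W\,dt\ge\Big(1-\frac C\nu\Big)\int_0^\tau U\,dt\ge\Big(1-\frac C\nu\Big)\Lambda,
\]
and Step~2 completes the proof.
\end{proof}

\subsection{Proofs of Theorem~\ref{theorem: sharp} and Corollary~\ref{corollary: dimension}}

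Let $0<c<2n$. Choose $\varepsilon$ such that $2n(1-2n^2\varepsilon)>c$. Next choose $\rho$ so large that $2n\rho'>c(\rho+n)$. By Lemma~\ref{lemma: brake}, for large $\nu$ every brake orbit is longer than $c(\rho+n)$. Lemmas~\ref{lemma: radius} and~\ref{lemma: closing} give a metric on $S^n$ and a point $p$ with $r(p)\le\rho+n$, such that every nonconstant geodesic loop at $p$ is longer than $c\,r(p)$. This proves Theorem~\ref{theorem: sharp}.

For this metric, $d\le2r(p)$ gives $\ell_2(p,p)\ge cd/2$. Now let $q_i\to p$. Any sequence of geodesics from $p$ to $q_i$ of length at most $cd/2$ subconverges to a geodesic loop at $p$, which must be constant. So, for $q$ close enough to $p$, every geodesic from $p$ to $q$ of length at most $cd/2$ is shorter than the injectivity radius, and there is only one such geodesic. Hence $\ell_2(p,q)\ge cd/2$. Letting $c\to2n$ proves Corollary~\ref{corollary: dimension}. \qed

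\end{document}
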